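\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\DF}{\operatorname{DF}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\env}[1]{\langle #1\rangle}

\begin{document}
\title{Semistable blowups with no polystable degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We construct a smooth polarised surface which is K-semistable but has no test configuration whose central fibre is a K-polystable variety. Thus the Jordan--H\"older property, known for Fano varieties, fails for general polarised manifolds. The surface is a blowup of a ruled surface and has no holomorphic vector fields. We find all its normal test configurations with vanishing Donaldson--Futaki invariant. Their central fibres have arbitrarily many components, and each can be broken further.
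\end{abstract}

\section{Introduction}
This paper is about the \textit{Jordan--H\"older problem} for K-stability: does every K-semistable polarised manifold degenerate to a K-polystable variety? Here a variety is reduced, but it may be reducible and have arbitrary singularities. We show that the answer is no in dimension two. This is the lowest possible dimension, since smooth curves are K-polystable.

In Geometric Invariant Theory a semistable point can be moved to a polystable one by a 1-parameter subgroup. For bundles on a curve this amounts to passing to the graded object of a Jordan--H\"older filtration. The corresponding property of K-stability is part of the expected picture of moduli of polarised varieties, in which K-polystable objects represent the K-semistable ones (see \cite{odaka,ahl} for this programme). Li, Wang and Xu \cite{lwx} proved it, together with uniqueness, for anticanonically polarised Fano varieties. For other polarisations Chen and Sun \cite{cs} proved that a smooth degeneration with a constant scalar curvature K\"ahler (cscK) metric is unique when it exists.

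The existence of a cscK metric is now known to be equivalent to a uniform version of K-polystability \cite{tru}. Liu's recent fivefold, analysed further by Tian and Zhang \cite{tz}, has no cscK metric because a Donaldson--Futaki invariant vanishes at an irrational value of a parameter. A K-polystable manifold is its own K-polystable degeneration, whether or not it is cscK, so examples of this kind do not answer our question. We shall make the invariant vanish on a whole \textit{interval} of parameters.

Let $C$ be a curve of genus $8$ and $M$ a line bundle of degree $4$ on $C$. Since $H^1(M^{-1})\neq0$ there is a nonsplit extension
\[0\to M^{-1}\to\cE\to\cO_C\to0.\]
On the ruled surface $W=\mathbb{P}(\cE)$ the quotient $\cO_C$ defines a section $S$ with normal bundle $M$. No section is disjoint from $S$, as it would split the extension. Choose eight distinct points of $S$. At each take coordinates $(z,w)$, with $z$ coming from $C$ and $S=\{w=0\}$. Let $X$ be the blowup of $W$ along the $0$-dimensional subscheme given at these points by
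\[(z^2,zw,w^3)=(z,w)(z,w^2).\]
Write $F$ for a fibre and $E$ for the exceptional Cartier divisor, and put
\[L=4S+2F-E.\]
We check in section \ref{config} that $X$ is smooth and $L$ is ample. The next three statements are proved in section \ref{futaki}.

\begin{teo}\label{main}
The surface $(X,L)$ is K-semistable and has no nonzero holomorphic vector field. No test configuration for $(X,L)$ has a K-polystable variety as its central fibre.
\end{teo}

We can describe every way in which K-stability fails. Let $\Sigma\subset X$ be the strict transform of $S$. Call $g:[0,4]\to\mathbb{R}$ \textit{admissible} if it is concave, nondecreasing and piecewise affine, with integer slopes, rational break points and $g(0)\in\mathbb{Q}$. Giving a section $s$ of $kL$ the weight $k\,g(\ord_\Sigma(s)/k)$ defines a test configuration $\cX_g$. We denote its central fibre by $X_g$ and the Donaldson--Futaki invariant by $\DF$.

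\begin{teo}\label{class}
The normal test configurations for $(X,L)$ with $\DF=0$ are exactly the $\cX_g$ for which all break points of $g$ lie in $[1,3]$. The scheme $X_g$ is reduced and has one irreducible component for each affine piece of $g$. It has a test configuration with $\DF=0$ whose central fibre has one more component.
\end{teo}

\begin{cor}\label{moduli}
Suppose a flat polarised family over a smooth pointed curve has fibre $(X,L)$ away from the marked point. Then its special fibre is not a K-polystable variety with reductive automorphism group. Consequently, no finite type moduli stack of polarised varieties containing $(X,L)$ has both a good moduli space and only K-polystable closed points.
\end{cor}

\begin{rem}
The mechanism is a cylinder which can be cut at any height at no cost. This is familiar for singular varieties and pairs. It appears for instance as the parallelograms in the decomposition of semistable polygons studied by Donaldson \cite{don} and Sz\'ekelyhidi \cite{sze}. The work here is to produce it from a smooth variety without boundary, and to control all test configurations without any symmetry assumption.
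\end{rem}

\noindent\textbf{Notation.} We work over $\mathbb{C}$ and write line bundles additively. Pullbacks of $L$ and $F$ keep their names. Divisors may have real coefficients, inequalities between them are coefficientwise, and $\equiv$ is numerical equivalence. The integer $k$ is always sufficiently divisible.

\section{Test configurations coming from the section}\label{config}
We first fix conventions. For a test configuration of a polarised surface write $c_0k^2+c_1k+O(1)$ for the dimension of the space of sections in degree $k$, and $w(k)=b_0k^3+b_1k^2+O(k)$ for its total weight. Following \cite{don},
\[\DF=\frac{c_1b_0}{c_0}-b_1.\]
The polarisation of a test configuration is an ample $\mathbb{Q}$-line bundle, so all exponents are allowed. K-semistability means that $\DF\geq0$ always. For K-polystability we use the weakest usual convention: in addition, a test configuration with $\DF=0$ becomes a product after normalisation.

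We need three standard facts, for which see \cite[\S\S2, 3, 5]{bhj}.
\begin{enumerate}
\item[(T1)] Test configurations correspond to finitely generated $\mathbb{Z}$-filtrations of the section ring $R=\bigoplus R_k$. The weight of a section is the order of vanishing along the central fibre of its invariant extension. The central fibre is $\Proj\gr R$.
\item[(T2)] For a test configuration of a normal variety, normalisation does not increase $\DF$. If the central fibre is reduced, the total space is already normal.
\item[(T3)] For a normal test configuration there are finitely many valuations $v_i$, divisorial or trivial, and rational numbers $a_i$ such that $s\in R_k$ has weight $\lfloor\lambda(s)\rfloor$, where
\[\lambda(s)=\min_i\,(v_i(s)+ka_i).\]
\end{enumerate}

The surface $X$ is obtained by blowing up each of the eight points and then the node of the resulting fibre, so it is smooth. Its singular fibres are chains $A_i+2E_i+A_i'$ with self-intersections $-2,-1,-2$. The section $\Sigma$ meets $A_i$, and $\Sigma^2=-4$. The pullback of $S$ is $\Sigma+\sum(A_i+E_i)$, and $E=\sum(2A_i+3E_i)$. Hence
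\[L=4\Sigma+\sum(2A_i+E_i)+2F.\]
This has degree $2$ on $\Sigma$, degree $1$ on each of $A_i,E_i,A_i'$, and degree $4$ on $F$. Any other curve meets $F$ positively and so has positive degree. Moreover $L^2=40$ and $K_X\cdot L=60$. Thus $L$ is ample and
\begin{equation}\label{df}
2\DF=-3b_0-2b_1.
\end{equation}

\begin{lemma}\label{fields}
$H^0(X,T_X)=0$.
\end{lemma}
\begin{proof}
A vector field is vertical because $C$ has genus at least $2$. It is tangent to $\Sigma$ because $\Sigma^2<0$. It therefore descends to $W$ and comes from an endomorphism of $\cE$ preserving $M^{-1}$. After subtracting a scalar, this endomorphism factors through a map $\cO_C\to\cE$. That map lands in $M^{-1}$ because the extension is nonsplit, so it is zero.
\end{proof}

Define two functions on $[0,4]$ by
\[p(x)=\min(2+4x,\,6,\,18-4x),\qquad
\nu(x)=\begin{cases}18&\text{if }1<x<3,\\14&\text{otherwise.}\end{cases}\]
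For a continuous function $g$ put
\[\Lambda(g)=\int_0^4(\nu-3p)\,g\,dx-2g(0)-2g(4).\]
The numbers in the construction are chosen to make the next lemma true.

\begin{lemma}\label{lambda}
If $g$ is continuous on $[0,4]$ and concave on each of $[0,1]$ and $[3,4]$, then $\Lambda(g)\geq0$. Equality holds if and only if $g$ is affine on both intervals.
\end{lemma}
\begin{proof}
The function $\nu-3p$ vanishes on $(1,3)$ and is invariant under $x\mapsto4-x$. So it is enough to consider
\[\Lambda_0(g)=\int_0^1(8-12x)\,g\,dx-2g(0).\]
This vanishes on affine functions. On $-\max(x-c,0)$ it takes the value $2c(1-c)^2$. Representing $g$ by the Green function of $[0,1]$ gives
\[\Lambda_0(g)=\int_{(0,1)}2c(1-c)^2\,d\sigma(c),\]
where $\sigma=-g''$ is a nonnegative measure.
\end{proof}

From now on $R_k=H^0(X,kL)$. Filter it by $\ord_\Sigma$ and call the graded pieces $\bar R_{k,m}$, for $0\leq m\leq4k$.

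\begin{lemma}\label{pieces}
The algebra $\bar R=\bigoplus\bar R_{k,m}$ is finitely generated. For $k\geq8$,
\[\dim\bar R_{k,m}=k\,p(m/k)-7-4\epsilon_{k,m},\]
where $\epsilon_{k,m}=1$ if $k<m<3k$ and $k+m$ is odd, and $\epsilon_{k,m}=0$ otherwise.
\end{lemma}
\begin{proof}
Near a special fibre, a section of $kL$ is a polynomial $\sum_{m\leq4k}f_m(z)w^m$ with
\[\ord_zf_m\geq\max\bigl(2k-m,\,(3k-m)/2,\,0\bigr).\]
Also $(k(4S+2F)-mS)\cdot S=18k-4m$. So the graded pieces of the direct image of $kL$ on $C$ are line bundles of degrees $kp(m/k)-4\epsilon_{k,m}$. For $k\geq8$ these exceed $14$, and the line bundles have no $H^1$. Hence $\bar R_{k,m}$ is the full space of sections of the $m$-th piece, which gives its dimension.

This description does not involve the extension class. Thus $\bar R$ is the section ring of the polarised surface built in the same way from $M^{-1}\oplus\cO_C$, and it is finitely generated.
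\end{proof}

\begin{lemma}\label{xg}
An admissible $g$ defines a normal test configuration $\cX_g$ with $2\DF(\cX_g)=\Lambda(g)$. The central fibre $X_g$ is reduced and has one irreducible component for each affine piece of $g$.
\end{lemma}
\begin{proof}
The weights $kg(\ord_\Sigma(s)/k)$ are integers. They define a multiplicative filtration because $g$ is concave and nondecreasing. Call its graded ring $\gr_gR$.

Filtering $\gr_gR$ further by $\ord_\Sigma$ gives the space $\bar R$ with a truncated product. Two homogeneous elements multiply as in $\bar R$ if their ratios $m/k$ lie in a common affine piece of $g$, and their product is zero otherwise. The part of $\bar R$ over a closed rational interval is finitely generated by Lemma \ref{pieces} and Gordan's lemma. So the truncated algebra is finitely generated. Lifting generators, so are $\gr_gR$ and the filtration.

Write $g=\min_jg_j$, with one affine function $g_j$ for each piece. The natural map $\gr_gR\to\gr_{g_j}R$ has a domain as target, so its kernel $\mathfrak{p}_j$ is prime. The class of $s$ lies outside $\mathfrak{p}_j$ exactly when $\ord_\Sigma(s)/k$ lies in the $j$-th piece. Hence $\bigcap\mathfrak{p}_j=0$. Since every order of vanishing occurs, no $\mathfrak{p}_j$ contains another or is irrelevant. This proves the claims about $X_g$, and normality follows from (T2).

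Finally, Lemma \ref{pieces} and the trapezium rule give
\[w(k)=k^3\int_0^4pg\,dx+k^2\Bigl(g(0)+g(4)-\frac12\int_0^4\nu g\,dx\Bigr)+O(k).\]
Now apply \eqref{df}.
\end{proof}

\begin{lemma}\label{refine}
For every admissible $g$, the variety $X_g$ has a test configuration with $\DF=0$ whose central fibre has one more irreducible component. In particular $X_g$ is not K-polystable.
\end{lemma}
\begin{proof}
Choose a rational $c\in(1,3)$ which is not a break point of $g$, and let $u(x)=\min(x,c)$. Take bases of the $R_k$ adapted to $\ord_\Sigma$. They induce bases of $\gr_gR$. Giving a basis element of order $m$ the weight $ku(m/k)$ defines a multiplicative filtration of $\gr_gR$.

Expand a product of two basis elements of $R$ in the basis. A term survives in the new graded ring when its $g$-weight and its $u$-weight are both additive. Both weights are superadditive, so this happens exactly when their sum is additive. The graded ring is therefore $\gr_{g+u}R$.

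We obtain a test configuration for $X_g$ with central fibre $X_{g+u}$. Its weights are those of $\cX_u$, so its invariant is $\Lambda(u)/2=0$. Its central fibre has more irreducible components than its total space. This remains true after normalisation, so the normalisation is not a product.
\end{proof}

\section{Zariski decomposition along the section}\label{zariski}
To treat arbitrary test configurations we need an inequality for a single nef divisor on a blowup of $X$. We subtract multiples of $\Sigma$ from it, as in the description of Okounkov polygons by Lazarsfeld and Musta\c{t}\u{a} \cite{lm}, and apply adjunction at each step. Abban and Zhuang \cite{az} use a related combination to estimate stability thresholds of Fano varieties.

Let $\mu:Y\to X$ be a birational morphism from a smooth projective surface. We write $K=K_Y$ and keep the name $\Sigma$ for the strict transform of $\Sigma$.

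If $D\geq0$ and $L-D$ is big, let $\env{D}$ be the smallest divisor $N\geq D$ such that $L-N$ is nef. It is the sum of $D$ and the negative part of the Zariski decomposition of $L-D$. By minimality, $D\mapsto\env{D}$ is monotone and convex. A section of $kL$ whose divisor is at least $kD$ has divisor at least $k\env{D}$.

On $X$ define
\[T(x)=\begin{cases}
x\Sigma&0\leq x\leq1,\\
x\Sigma+\frac{x-1}{2}\sum A_i&1\leq x\leq3,\\
x\Sigma+(x-2)\sum A_i+(x-3)\sum E_i&3\leq x\leq4.
\end{cases}\]

\begin{lemma}\label{T}
For $0\leq x<4$ we have $\env{x\Sigma}=\mu^*T(x)$ on $Y$, and
\[(L-\mu^*T(x))\cdot\Sigma=p(x).\]
\end{lemma}
\begin{proof}
First work on $X$. The divisor $L-T(x)=T(4)-T(x)+2F$ is effective. It has degree $p(x)$ on $\Sigma$, degree $4-x$ on $F$, and nonnegative degree on $A_i$ and $E_i$. So it is nef and big. It is orthogonal to the components of $T(x)-x\Sigma$, whose intersection matrix is negative definite. This proves the lemma on $X$.

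On $Y$, suppose $N\geq x\Sigma$ and $L-N$ is nef. Then $L-\mu_*N$ is nef, so $\mu_*N\geq T(x)$. The negativity lemma gives $N\geq\mu^*\mu_*N\geq\mu^*T(x)$.
\end{proof}

Now fix $N\geq0$ on $Y$ such that $P=L-N$ is nef and big. Let $\alpha$ be the coefficient of $\Sigma$ in $N$, and let $B$ be the reduced sum of the other components of $N$. Let $\beta>\alpha$ be the supremum of the $x$ for which $P-(x-\alpha)\Sigma$ is big. Intersecting with $F$ shows that $\beta\leq4$. For $\alpha\leq x<\beta$ put
\[N(x)=\env{N+(x-\alpha)\Sigma},\qquad P(x)=L-N(x),\qquad d(x)=P(x)\cdot\Sigma.\]
The coefficient of $\Sigma$ in $N(x)$ is exactly $x$. Otherwise a convex combination of $N$ and $N(x)$ would contradict minimality.

It follows that the negative part of $P-(x-\alpha)\Sigma$ does not contain $\Sigma$, and is nondecreasing and convex in $x$. Its support $\cC(x)$ is negative definite, so it changes only finitely many times. While the support is constant, the negative part is determined by linear equations. Thus $N(x)$ is continuous and piecewise affine, and it extends continuously to $x=\beta$. The nef class $Q=P(\beta)$ has $Q^2=0$, by continuity of the volume.

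Away from finitely many $x$ let $Z(x)=N'(x)$. This is the unique divisor orthogonal to $\cC(x)$ which differs from $\Sigma$ by a divisor supported on $\cC(x)$. Since $P(x)\cdot Z(x)=d(x)$, we have
\begin{equation}\label{slice}
P=Q+\int_\alpha^\beta Z(x)\,dx,\qquad P^2=2\int_\alpha^\beta d(x)\,dx.
\end{equation}

We use the following description of the different on a surface \cite[\S3.3]{kol}. Let $\bar\Sigma+\bar B$ be a reduced curve on a normal surface $\bar Y$. Let $q$ be a point of the normalisation of $\bar\Sigma$, with image $\bar q$. Pullbacks are understood in Mumford's numerical sense.
\begin{itemize}
\item If $(\bar Y,\bar\Sigma+\bar B)$ is plt at $\bar q$, then $\bar q\notin\bar B$, the curve $\bar\Sigma$ is smooth at $\bar q$, and $\bar Y$ has a cyclic quotient singularity there of some order $r\geq1$. The different has coefficient $1-1/r$ at $q$.
\item Otherwise the different has coefficient at least $1$ at $q$.
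\end{itemize}

\begin{lemma}\label{adj}
Let $I\subset(\alpha,\beta)\setminus\{1,3\}$ be an open interval on which $\cC(x)$ is constant. For $x\in I$,
\[(K+\Sigma+B)\cdot Z(x)\geq\nu(x).\]
If equality holds, then $Z(x)=\mu^*T'(x)$ and $Z(x)$ is orthogonal to every component of $B$.
\end{lemma}
\begin{proof}
Contract $\cC=\cC(x)$ to obtain a normal analytic surface $\bar Y$. Let $\bar\Sigma$ and $\bar B$ be the pushforwards of $\Sigma$ and $B$. Then $Z=Z(x)$ is the numerical pullback of $\bar\Sigma$, so
\[(K+\Sigma+B)\cdot Z=14+\deg\Diff_\Sigma(\bar B).\]

Suppose the pair is plt at the image $\bar q$ of a point $q\in\Sigma$. Let $\cC_q$ be the fibre of $Y$ over $\bar q$. We claim that
\begin{equation}\label{local}
Z=\mu^*T'(x)\quad\text{near }\cC_q.
\end{equation}
By Lemma \ref{T} the divisor $\delta=N(x)-\mu^*T(x)$ is effective, and it is supported on $B\cup\cC$. Since $\bar q\notin\bar B$, every component of $B\cup\cC$ which meets $\cC_q$ lies in $\cC_q$. Let $\delta_q$ be the part of $\delta$ supported on $\cC_q$. For a curve $\Gamma\subset\cC_q$,
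\[\delta_q\cdot\Gamma=\delta\cdot\Gamma=(L-\mu^*T(x))\cdot\Gamma-P(x)\cdot\Gamma\geq0,\]
because $P(x)\cdot\Gamma=0$. Hence $\delta_q^2\geq0$, and negative definiteness gives $\delta_q=0$. So $N(x)=\mu^*T(x)$ near $\cC_q$ for all $x\in I$. Differentiating proves \eqref{local}.

Now let $1<x<3$ and let $q$ lie in the $i$-th special fibre. The connected curve $\mu^{-1}(A_i)$ passes through $q$. It lies in $B\cup\cC$ since $N(x)\geq\mu^*T(x)$. In the plt case it therefore lies in $\cC_q$. By \eqref{local}, the strict transform of $A_i$ then has coefficient $1/2$ in $Z$. So $\bar\Sigma$ is not Cartier at $\bar q$, and $r\geq2$. In either case the different is at least $1/2$ at each of these eight points. As the different is always effective, the inequality follows for all $x$.

If equality holds, every coefficient of the different is less than $1$. The pair is then plt along $\bar\Sigma$. Hence $\bar B$ misses $\bar\Sigma$, which gives the orthogonality. Also \eqref{local} holds for all $q$. Both $Z$ and $\mu^*T'(x)$ have connected support containing $\Sigma$, so they are equal.
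\end{proof}

\begin{lemma}\label{end}
If $Q\cdot F>0$ then $(K+\Sigma)\cdot Q>0$.
\end{lemma}
\begin{proof}
In each fibre of $Y\to C$ contract all components which do not meet $\Sigma$. The result is a $\mathbb{P}^1$-bundle. Let $e_j$ be the total transforms of the exceptional curves, and write
\[Q\equiv f\Sigma+aF-\sum m_je_j,\qquad f=Q\cdot F>0.\]
Both $e_j$ and $F-e_j$ are effective classes, so $0\leq m_j\leq f$. From $Q^2=0$ we get
\[f^2\Sigma^2+2af=\sum m_j^2\leq f\sum m_j.\]
Therefore
\[(K+\Sigma)\cdot Q=14f-a+\sum m_j\geq14f+f\Sigma^2+a=14f+Q\cdot\Sigma>0.\qedhere\]
\end{proof}

Put $\ell_0=d(\alpha)$ if $\alpha=0$, and $\ell_0=0$ otherwise. Likewise put $\ell_4=d(\beta)$ if $\beta=4$, and $\ell_4=0$ otherwise.

\begin{lemma}\label{key}
We have
\[(K+N_{\mathrm{red}})\cdot P\geq\int_\alpha^\beta\nu\,dx-\ell_0-\ell_4.\]
Suppose that equality holds and that $d(\beta)=p(\beta)$. Then $\beta\notin(3,4)$. If moreover $\beta=4$, then $N=\mu^*T(\alpha)$.
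\end{lemma}
\begin{proof}
The left hand side equals $(K+\Sigma+B)\cdot P-\ell_0$. By \eqref{slice} and Lemma \ref{adj} it suffices to prove
\begin{equation}\label{Q}
(K+\Sigma+B)\cdot Q\geq-\ell_4.
\end{equation}
If $Q\cdot F>0$ this holds strictly, by Lemma \ref{end}. Otherwise the Hodge index theorem gives $Q\equiv d(\beta)F$, and we may assume $d(\beta)>0$.

The curves of $\cC(x)$ are orthogonal to $Q$, so they are vertical. Hence $Z(x)\cdot F=1$ and $P\cdot F=\beta-\alpha$, that is
\[(N-\alpha\Sigma)\cdot F=4-\beta.\]
So $B\cdot F=0$ if $\beta=4$, and $B\cdot F\geq1$ if $\beta<4$. The left hand side of \eqref{Q} is $d(\beta)(B\cdot F-1)$, and \eqref{Q} follows.

Now assume equality and $d(\beta)=p(\beta)$. Then $Q\equiv p(\beta)F$, and equality holds in \eqref{Q} and in Lemma \ref{adj}.

If $3<\beta<4$ then $B\cdot F=1$, so $B$ contains a section $\Gamma\neq\Sigma$. For $x$ close to $\beta$ the divisor $Z(x)=\mu^*T'(x)$ is the pullback of $S$, and $Z(x)\cdot\Gamma=0$. The image of $\Gamma$ in $W$ is then a section disjoint from $S$, which is impossible.

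If $\beta=4$ then \eqref{slice} gives
\[P\equiv2F+\mu^*(T(4)-T(\alpha))=L-\mu^*T(\alpha).\]
So $N-\mu^*T(\alpha)$ is numerically trivial. It is vertical since $B\cdot F=0$. By Zariski's lemma it is a combination $\sum r_jF_j$ of distinct full fibres, with $\sum r_j=0$. Every fibre has a component which does not occur in $\mu^*T(\alpha)$. As $N\geq0$, all the $r_j$ are nonnegative, and hence zero.
\end{proof}

\section{The Donaldson--Futaki invariant}\label{futaki}
Let $\cX$ be a normal test configuration for $(X,L)$, with $v_i$, $a_i$ and $\lambda$ as in (T3). Changing the linearisation adds a constant to the $a_i$ and does not affect $\DF$. We may thus assume that all $a_i>0$.

Choose $\mu:Y\to X$ so that each nontrivial $v_i$ is a multiple of the order of vanishing along a curve in $Y$. For $t\geq0$ let $D_t$ be the smallest effective divisor on $Y$ with $v_i(D_t)\geq t-a_i$ for all nontrivial $v_i$. It is convex and nondecreasing in $t$, and $D_0=0$.

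Let $\tau$ be the supremum of those $t$ for which $L-D_t$ is big and $t\leq a_i$ for every trivial $v_i$. Then $0<\tau<\infty$. If $\lambda(s)\geq kt$ then $L-D_t$ is pseudoeffective, and by convexity $L-D_{t'}$ is big for $t'<t$. Hence $\lambda(s)\leq k\tau$ for every nonzero $s\in R_k$.

For $0\leq t<\tau$ put
\[N_t=\env{D_t},\qquad P_t=L-N_t.\]
The divisor $N_t$ is convex, nondecreasing and continuous in $t$, with $N_0=0$. Only finitely many curves occur in the $N_t$, since negative parts have at most as many components as the Picard number of $Y$.

\begin{lemma}\label{rr}
\[2\DF(\cX)\geq\int_0^\tau\Bigl(\bigl(K+(N_t)_{\mathrm{red}}\bigr)\cdot P_t-\frac32P_t^2\Bigr)dt.\]
\end{lemma}
\begin{proof}
For $t<\tau$, the sections with $\lambda(s)\geq kt$ form the space $H^0(Y,V_{k,t})$, where
\[V_{k,t}=kL-\lceil kN_t\rceil=kP_t-\Phi_{k,t},\qquad\Phi_{k,t}=\lceil kN_t\rceil-kN_t.\]
The divisors $\Phi=\Phi_{k,t}$ lie in a fixed compact set. Comparing $\lambda$ with $\lfloor\lambda\rfloor$ gives
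\begin{equation}\label{weight}
w(k)\leq k\int_0^\tau h^0(V_{k,t})\,dt\leq w(k)+\dim R_k.
\end{equation}

We first show that $\int_0^\tau h^1(V_{k,t})\,dt=o(k)$. Choose a smooth ample curve $H$ with $H-K-\Phi$ ample for all $\Phi$. By Kodaira vanishing $h^1(V_{k,t}+H)=0$. So
\[h^1(V_{k,t})\leq h^0\bigl((V_{k,t}+H)|_H\bigr)=O(k),\]
uniformly in $t$.

Now fix $t$. The curves orthogonal to $P_t$ are finite in number and have negative definite intersection matrix. Choose an effective integral divisor $J$ supported on them such that $J+K+\Phi$ is negative on each of them, for all $\Phi$. Then $kP_t-(J+K+\Phi)$ is ample for large $k$, as one sees by writing $P_t$ as an ample class plus an effective one. Kodaira vanishing gives $h^1(V_{k,t})\leq h^1(V_{k,t}|_J)$. This is bounded in $k$, since $V_{k,t}$ has bounded degree on each component of $J$. Dominated convergence proves the claim.

For fixed $t$ and large $k$ we also have $h^2(V_{k,t})=0$. Riemann--Roch gives
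\[\chi(V_{k,t})=\frac{k^2}{2}P_t^2-k\Bigl(\frac K2+\Phi_{k,t}\Bigr)\cdot P_t+O(1),\]
uniformly in $t$. From \eqref{weight} and dominated convergence we get $b_0=\frac12\int_0^\tau P_t^2\,dt$.

Let $n(t)$ be the coefficient of a curve in $N_t$. It is convex and $n(0)=0$. So it is strictly increasing, with positive derivative almost everywhere, on the set $\{n>0\}$. By the Riemann--Lebesgue lemma, $\lceil kn\rceil-kn$ tends weakly to $1/2$ on this set. It is zero elsewhere. Using $h^0\leq\chi+h^1$ in \eqref{weight} we conclude that
\[b_1\leq-\frac12\int_0^\tau\bigl(K+(N_t)_{\mathrm{red}}\bigr)\cdot P_t\,dt.\]
Now apply \eqref{df}.
\end{proof}

Apply section \ref{zariski} to $N=N_t$. Denote the resulting quantities by $\alpha_t$, $\beta_t$, $d(x,t)$, $\ell_0(t)$ and $\ell_4(t)$. We assemble them into a concave function on the polygon
\[\Delta=\{(x,y):0\leq x\leq4,\ 0\leq y\leq p(x)\}.\]
This is a version of the concave transform of Boucksom and Chen \cite{bc}.

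The divisor $N_t(x)$ equals $\env{\max(D_t,x\Sigma)}$, so it is convex in $(x,t)$ and nondecreasing in $t$. The function $\alpha_t$ is convex. The function $\beta_t$ is the supremum of the $x$ for which $L-\max(D_t,x\Sigma)$ is big. It is therefore concave and nonincreasing, hence continuous on $[0,\tau)$, and $\beta_0=4$. In particular
\[\Omega=\{(x,t):0\leq t<\tau,\ \alpha_t\leq x<\beta_t\}\]
is convex.

On $\Omega$ the coefficient of $\Sigma$ in $N_t(x)$ is $x$, and all other curves meet $\Sigma$ nonnegatively. Hence $d$ is concave on $\Omega$, and $d(x,t)\leq d(x,0)=p(x)$. The closure of
\[\{(x,y,t):(x,t)\in\Omega,\ 0\leq y\leq d(x,t)\}\]
is thus a convex body which contains $\Delta\times\{0\}$ and projects onto $\Delta$. It is the region under the graph of a concave upper semicontinuous function $G:\Delta\to[0,\tau]$. This function is nonincreasing in $y$. It is continuous because $\Delta$ is a polygon \cite[Theorem 10.2]{rock}. Put
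\[h(x)=G(x,0),\qquad\gamma(x)=\int_0^1G(x,\theta p(x))\,d\theta.\]
Then $h\geq\gamma$. The function $\gamma$ is continuous, and it is concave on $[0,1]$ and on $[3,4]$ because $p$ is affine there.

\begin{lemma}\label{bound}
\[2\DF(\cX)\geq\int_0^4\nu\,(h-\gamma)\,dx+\Lambda(\gamma)\geq0.\]
If $\DF(\cX)=0$, then $N_t=\mu^*T(\alpha_t)$ for all $t\in[0,\tau)$.
\end{lemma}
\begin{proof}
By \eqref{slice} and Fubini's theorem,
\[\frac12\int_0^\tau P_t^2\,dt=\int_\Delta G=\int_0^4p\gamma\,dx,\qquad
\int_0^\tau\!\!\int_{\alpha_t}^{\beta_t}\nu\,dx\,dt=\int_0^4\nu h\,dx.\]
If $\ell_0(t)>0$ then $G\geq t$ on the segment $\{0\}\times[0,\ell_0(t)]$. So
\[\int_0^\tau\ell_0(t)\,dt\leq\int_0^2G(0,y)\,dy=2\gamma(0).\]
In the same way $\int_0^\tau\ell_4(t)\,dt\leq2\gamma(4)$. Substituting Lemma \ref{key} into Lemma \ref{rr} gives
\[2\DF(\cX)\geq\int_0^4\nu h\,dx-2\gamma(0)-2\gamma(4)-3\int_0^4p\gamma\,dx,\]
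which is the first inequality. The second follows from $h\geq\gamma$ and Lemma \ref{lambda}.

Suppose $\DF(\cX)=0$. Then $h=\gamma$, so $G$ does not depend on $y$. Thus $d(x,t)=p(x)$ in the interior of $\Omega$, and $d(\beta_t,t)=p(\beta_t)$ for $0<t<\tau$. Moreover equality holds in Lemma \ref{key} for almost every $t$. So $\beta_t\notin(3,4)$ for almost every $t$. As $\beta_t$ is continuous and $\beta_0=4$, we get $\beta_t=4$ for all $t$. Lemma \ref{key} now gives $N_t=\mu^*T(\alpha_t)$ for almost every $t$, and by continuity for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
In view of Lemmas \ref{lambda}, \ref{xg} and \ref{refine}, it remains to show that a normal $\cX$ with $\DF(\cX)=0$ is of the form $\cX_g$. Define
\[g(x)=\min_i\,\bigl(v_i(T(x))+a_i\bigr).\]
This is nondecreasing and piecewise affine, with rational data.

Let $s\in R_k$ be nonzero and put $x=\ord_\Sigma(s)/k$. By Lemma \ref{T} we have $\dv s\geq kT(x)$, so $\lambda(s)\geq kg(x)$. Conversely let $0\leq t<\lambda(s)/k$. Then $t<\tau$ and $\mu^*\dv s\geq kN_t$, so $x\geq\alpha_t$. By Lemma \ref{bound},
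\[\mu^*T(x)\geq\mu^*T(\alpha_t)=N_t\geq D_t,\]
and hence $g(x)\geq t$. This proves that
\[\lambda(s)=k\,g(\ord_\Sigma(s)/k).\]
Since $\lambda$ is superadditive on products and every order of vanishing occurs, $g$ is concave.

Suppose some slope of $g$ is not an integer. Then the fractional part of $kg(m/k)$ is bounded away from zero for a fixed positive proportion of the $m$. By Lemma \ref{pieces}, rounding down lowers the total weight by at least a positive multiple of $k^2$. The computation in Lemma \ref{xg} then gives $2\DF(\cX)>\Lambda(g)\geq0$, a contradiction. So $g$ is admissible and $\cX=\cX_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
K-semistability follows from (T2) and Lemma \ref{bound}. The statement about vector fields is Lemma \ref{fields}.

Suppose the central fibre of a test configuration $\cX$ is a K-polystable variety. The induced $\mathbb{C}^*$-action and its inverse define product test configurations for this fibre, with invariants $\pm\DF(\cX)$. Hence $\DF(\cX)=0$. The central fibre is reduced, so $\cX$ is normal by (T2). By Theorem \ref{class} the central fibre is some $X_g$. This contradicts Lemma \ref{refine}.
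\end{proof}

\begin{proof}[Proof of Corollary \ref{moduli}]
Embed the family by a high power of the polarisation. The Hilbert point of the special fibre lies in the closure of the orbit of the Hilbert point of $X$. A point of an orbit closure which has reductive stabiliser is the limit of a point of the orbit under a 1-parameter subgroup. This is Donaldson's application of Luna's slice theorem \cite{donb}. So a special fibre with reductive automorphism group is the central fibre of a test configuration, and Theorem \ref{main} applies.

For the last statement, the closure of the point $(X,L)$ in a stack of finite type contains a closed point. If the stack has a good moduli space, this point has reductive stabiliser \cite{alp}. By the first part it is not K-polystable.
\end{proof}

\begin{rem}
The polynomial $2c(1-c)^2$ in Lemma \ref{lambda} plays the role of the extremal polynomial of a projective bundle \cite{acgt}, whose values are, up to a positive factor, the invariants of deformations to the normal cone \cite{rt}. A nonzero polynomial cannot vanish on an interval. Blowing up makes the corresponding function only piecewise polynomial, and the double curves $E_i$ raise $\nu$ from $14$ to $18$ on $(1,3)$. This allows it to vanish on all of $[1,3]$ while staying positive on both sides.
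\end{rem}

\end{document}
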